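# The Closure of the Set of Connection Laplacians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all strong limits of the heat semigroups of smooth unitary connections on a Hermitian vector bundle over a Riemannian manifold of dimension at least two. They are exactly the self-adjoint semigroups which satisfy the diamagnetic inequality. The manifold, the bundle and the rank are arbitrary, and no potentials are used in the approximation. As an application, the Lieb–Thirring inequalities of order $\gamma\ge 3/2$ hold with the semiclassical constant for every self-adjoint semigroup on $L^2(\mathbb R^d)$ dominated by the heat semigroup. We also show that the result is special to the full unitary group. In particular, there is a reversible invariant Markov process on a circle bundle which covers Brownian motion but is not a limit of horizontal Brownian motions.

**Contents.** 1. Introduction. 2. Definitions of Diamagnetic Forms with Examples. 3. Differentiation of Finite Energy Sections. 4. Approximation by Smooth Connections. 5. Eigenvalue Inequalities. 6. Smaller Structure Groups. 7. Appendix.

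## 1 Introduction

By the work of Kato [11], Simon [19], and Hess, Schrader and Uhlenbrock [10], every unitary connection $\nabla$ satisfies the diamagnetic inequality
$$|e^{-t\nabla^*\nabla}u|\le e^{t\Delta}|u|.\tag{1.1}$$
Semigroups with this property have since been studied abstractly. See [17, 13] for criteria in terms of quadratic forms, [1] for a representation of real dominated forms, and [18, 6] for eigenvalue estimates. Recently Misumi [14] associated a stochastic transport to every dominated form.

Inequality (1.1) survives strong limits, but the property of being a connection Laplacian does not. Strong magnetic fields can produce Dirichlet conditions [9], and oscillating fields produce a potential, as in the renormalization in [15]. This raises the *closure problem*: which semigroups are limits of heat semigroups of smooth connections? The corresponding problem for Dirichlet Laplacians on varying domains was solved by Dal Maso and Mosco [4], and for diffusions with varying conductivity by Camar-Eddine and Seppecher [2]. To our knowledge it has not been solved for connections, even for magnetic Laplacians on $\mathbb R^2$.

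In this paper we solve the closure problem for Hermitian bundles of every rank. The results are outlined next.

### 1.1 Summary of Results

Let $M$ be a connected Riemannian manifold without boundary, of dimension $d\ge2$ and not necessarily complete. Let $E\to M$ be a Hermitian complex vector bundle of rank $n$. Our main result, Theorem 2.6, says that a self-adjoint semigroup $T_t$ on $L^2(E)$ satisfies $|T_tu|\le e^{t\Delta}|u|$ if and only if there are smooth unitary connections $\nabla^j$ on $E$ with
$$e^{-t(\nabla^j)^*\nabla^j}\longrightarrow T_t\quad\text{strongly for every }t>0.$$

The form domain of $T_t$ need not contain any nonzero continuous section. Its sections may also span subspaces of varying dimension in the fibers (see Example 2.5). There is therefore no connection one-form to mollify. Instead, Proposition 3.4 extracts a covariant derivative from the kernel of $T_t$. Proposition 3.6 then shows that, locally, $n$ pointwise orthogonal sections generate the form domain. We mollify the inner products of these sections and of their derivatives. This produces smooth connections with potentials (Proposition 4.3), and the potentials are removed in Lemma 4.1.

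Corollary 5.1 transfers eigenvalue bounds from smooth connections to all dominated semigroups with no loss in the constant. The general transfer theorems of [18, 6], which start from the dominating operator alone, lose a factor.

Section 6 concerns smaller structure groups, for which we prove obstructions but do not obtain a complete description. Theorem 2.6 fails for real bundles (Example 6.1). Its natural analogue for principal bundles fails already for $U(1)$ over a surface (Theorem 6.2 and Corollary 6.3).

## 2 Definitions of Diamagnetic Forms with Examples

### 2.1 Review of Closed Forms

We write $\langle\cdot,\cdot\rangle$ for fiber inner products and $(\cdot,\cdot)$ for $L^2$ inner products. Both are linear in the first variable.

**Notation 2.1.** A *form* is a nonnegative closed Hermitian form $q$ on $L^2(E)$. Its domain $\mathcal F$ need not be dense, and $q(u)=\infty$ for $u\notin\mathcal F$. With the norm $\|u\|_q^2=q(u)+\|u\|^2$, the space $\mathcal F$ is a separable Hilbert space. If $H$ is the associated operator in the $L^2$ closure of $\mathcal F$, we set $T_t=e^{-tH}$ and $R=(1+H)^{-1}$, both extended by zero on $\mathcal F^\perp$.

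By the spectral theorem,
$$q_t(u):=t^{-1}(u-T_tu,u)\uparrow q(u)\quad\text{as }t\downarrow0.\tag{2.1}$$

**Theorem 2.2 (Mosco [16]).** *For forms $q_j$ and $q$, strong convergence of the semigroups for all $t>0$ is equivalent to strong convergence of the resolvents. It is also equivalent to the following pair of conditions.*

1. *If $u_j\rightharpoonup u$ weakly, then $q(u)\le\liminf q_j(u_j)$.*
2. *For each $u$ there are $u_j\to u$ with $\limsup q_j(u_j)\le q(u)$.*

In this case we write $q_j\to q$. This convergence is metrizable, since the resolvents are contractions on a separable space. By a diagonal argument, it suffices to check item 2 on a dense subspace of $\mathcal F$.

**Remark 2.3.** Suppose $u_k\to u$ in $L^2$ and $\sup q(u_k)<\infty$. Then $u_k\rightharpoonup u$ weakly in $\mathcal F$. Hence $u$ lies in the $\|\cdot\|_q$-closure of any subspace containing all the $u_k$.

### 2.2 Diamagnetic Forms

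Let $\mathcal E(f)=\int|df|^2$ on $H_0^1=H^1_0(M)$. Let $P_t=e^{t\Delta}$ be its semigroup and $p_t(x,y)>0$ its kernel. Given a smooth unitary connection $\nabla$ and a smooth bounded Hermitian endomorphism $V\ge0$, let $q_{\nabla,V}$ be the closure of
$$\int\big(|\nabla u|^2+\langle Vu,u\rangle\big),\qquad u\in C_c^\infty(E).$$
We abbreviate $q_{\nabla,0}$ to $q_\nabla$.

**Definition 2.4.** A form is **diamagnetic** if $|T_tu|\le P_t|u|$ a.e. for all $u\in L^2(E)$ and $t>0$.

**Example 2.5.**

1. Every $q_\nabla$ is diamagnetic. See [7] for (1.1) on arbitrary manifolds.
2. If $q$ is diamagnetic and $W$ is a measurable unitary section of $\operatorname{End}(E)$, then $q\circ W$ is diamagnetic.
3. On $\mathbb R^d\times\mathbb C^2$, restrict $\int|du|^2$ to those $u\in H^1$ whose second component vanishes on a fixed hyperplane. The heat kernel is diagonal with entries between $0$ and $p_t$, so this form is diamagnetic. Along the hyperplane its sections span only a line.

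### 2.3 The Closure Theorem

Let $\mathcal C$ denote the closure of $\{q_\nabla:\nabla\text{ is a smooth unitary connection on }E\}$.

**Theorem 2.6.** *A form belongs to $\mathcal C$ if and only if it is diamagnetic.*

The proof is given in Section 4.3, after the necessary preliminary results.

## 3 Differentiation of Finite Energy Sections

Throughout Sections 3 and 4, $q$ is a fixed diamagnetic form.

### 3.1 The Parallelism of a Diamagnetic Form

Choose a measurable orthonormal frame of $E$. For sets $A,B$ of finite measure, the matrix of $(\xi,\eta)\mapsto(T_t1_B\xi,1_A\eta)$ has operator norm at most $\iint_{A\times B}p_t$. Thus $T_t$ defines a functional of norm at most one on matrix valued $L^1(p_t\,dx\,dy)$, where matrices carry the trace norm. By duality and self-adjointness,
$$T_tu(x)=\int p_t(x,y)U_t(x,y)u(y)\,dy,\qquad \|U_t(x,y)\|\le1,\qquad U_t(y,x)=U_t(x,y)^*.$$

The maps $U_t(x,y):E_y\to E_x$ are a measurable version of the parallelisms of Driver and Semko [5]. There a smooth parallelism is differentiated on the diagonal to give a covariant derivative. Here the derivative will be taken in $L^2$.

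**Notation 3.1.** Let $dm_t=(2t)^{-1}p_t(x,y)\,dx\,dy$ and $k_t=t^{-1}(1-P_t1)\geq 0$. For a function $\phi$ and a section $u$, put
$$\phi_{x,y}=\phi(y)-\phi(x),\qquad \delta_tu(x,y)=U_t(x,y)u(y)-u(x),$$
$$b_t(u)(x,y)=|u(x)|^2+|u(y)|^2-2\operatorname{Re}\langle U_t(x,y)u(y),u(x)\rangle .$$
Let $\operatorname{sgn}u=u/|u|$ where $u\neq0$, and $\operatorname{sgn}u=0$ elsewhere. Finally set $\mathcal F_b=\mathcal F\cap L^\infty$ and $\mathcal A=\mathbb C1+(H_0^1\cap L^\infty)$.

The algebra $\mathcal A$ is stable under composition with Lipschitz functions. The function $b_t(u)$ is symmetric in $(x,y)$, and $|\delta_tu|^2\le b_t(u)\le2|u(x)|^2+2|u(y)|^2$. Expanding (2.1) gives
$$q_t(u)=\iint b_t(u)\,dm_t+\int k_t|u|^2=\iint|\delta_tu|^2dm_t+(V_tu,u),\tag{3.1}$$
where
$$V_t(y)=k_t(y)+\frac1{2t}\int p_t(x,y)\big(I-U_t(x,y)^*U_t(x,y)\big)dx\ \ge0.$$
In the same way, $\iint|f_{x,y}|^2dm_t+\int k_t|f|^2\uparrow\mathcal E(f)$. We will also use the product rule
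$$\delta_t(\phi u)=\phi(y)\,\delta_tu+\phi_{x,y}\,u(x).\tag{3.2}$$

The first two items below are the familiar ideal properties of a dominated form [17, 13].

**Lemma 3.2.**

1. *If $u\in\mathcal F$, then $|u|\in H_0^1$ and $\mathcal E(|u|)\le q(u)$.*
2. *If also $f\in H_0^1$ and $0\le f\le|u|$, then $q(f\operatorname{sgn}u)\le\mathcal E(f)+q(u)$.*
3. *If $u\in\mathcal F_b$ and $\phi\in\mathcal A$, then $q(\phi u)^{1/2}\le\|\phi\|_\infty q(u)^{1/2}+\|u\|_\infty\|d\phi\|$.*
4. *If $u,v\in\mathcal F_b$, then $\langle u,v\rangle\in H^1_0\cap L^\infty$.*

**Proof.** We have
$$b_t(u)=(|u|_{x,y})^2+2|u(x)||u(y)|\,c,\qquad c=1-\operatorname{Re}\langle U_t\operatorname{sgn}u(y),\operatorname{sgn}u(x)\rangle\ge0.$$
The same formula holds for $f\operatorname{sgn}u$, with $f$ in place of $|u|$ and the same $c$. Items 1 and 2 now follow from (3.1) and (2.1). Item 3 follows from (3.2), the second expression in (3.1), and the triangle inequality. Item 4 follows from item 1 by polarization. ∎

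**Lemma 3.3.** *If $u\in\mathcal F$ and $\phi\in C_c^\infty(M)$, then $\iint|\phi_{x,y}|^2\,b_t(u)\,dm_t\to0$ as $t\downarrow0$.*

**Proof.** By the Cauchy–Schwarz inequality and symmetry, the square of this integral is at most $4q(u)\iint|\phi_{x,y}|^4|u(x)|^2dm_t$. This tends to zero by Lemma 7.1. ∎

### 3.2 A Diamagnetic Form Determines a Covariant Derivative

The next construction is in the spirit of the derivations of Cipriani and Sauvageot [3].

**Proposition 3.4.** *There is a linear map $D:\mathcal F_b\to L^2(T^*M\otimes E)$ with the following properties for $u,v\in\mathcal F_b$ and $\phi\in C_c^\infty(M)$.*

1. *$D(\phi u)=d\phi\otimes u+\phi\,Du$.*
2. *$d\langle u,v\rangle=\langle Du,v\rangle+\langle u,Dv\rangle$.*
3. *The form $\kappa(u,v):=q(u,v)-(Du,Dv)$ is nonnegative, and $\kappa(\phi u,v)=\kappa(u,\bar\phi v)$.*

**Proof.** Let $t$ run through $1,\frac12,\frac13,\dots$, and take all limits along a fixed free ultrafilter. Consider norm bounded sequences $F_t\in L^2(m_t)$ with $F_t(x,y)\in E_x$, with inner product $\lim\iint\langle F_t,F_t'\rangle dm_t$. Dividing by null vectors and completing gives a Hilbert space $\mathcal H$. Bounded functions of $x$ act on $\mathcal H$ by multiplication.

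For $\phi_i\in C_c^\infty(M)$ and $w_i\in L^2(E)$, let $\iota(\sum_id\phi_i\otimes w_i)$ be the constant sequence $\sum_i(\phi_i)_{x,y}\,w_i(x)$. By Lemma 7.1, $\iota$ preserves norms. It is therefore well defined and extends to an isometry $L^2(T^*M\otimes E)\to\mathcal H$. It commutes with multiplication by bounded functions, and so does $\iota^*$.

Set $\delta u=(\delta_tu)_t\in\mathcal H$ and $Du=\iota^*\delta u$. By (3.2) and Lemma 3.3,
$$\delta(\phi u)=\phi\,\delta u+\iota(d\phi\otimes u).$$
Applying $\iota^*$ proves item 1. Applying $I-\iota\iota^*$ shows that $e(u):=(I-\iota\iota^*)\delta u$ satisfies $e(\phi u)=\phi\,e(u)$. By (3.1),
$$\kappa(u,v)=(e(u),e(v))_{\mathcal H}+\lim(V_tu,v),$$
and item 3 follows.

For item 2, take real $\phi,\psi\in C_c^\infty(M)$. Since $2\operatorname{Re}\langle\delta_tu,u(x)\rangle=(|u|^2)_{x,y}-b_t(u)$,
$$2\operatorname{Re}(Du,\psi\,d\phi\otimes u)=\lim\iint\psi(x)\phi_{x,y}\big[(|u|^2)_{x,y}-b_t(u)\big]dm_t.$$
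By symmetry, the term containing $b_t(u)$ equals $\frac12\iint\psi_{x,y}\phi_{x,y}b_t(u)\,dm_t$. It tends to zero by Lemma 3.3. Again by symmetry, the other term equals
$$-\iint|u(x)|^2\big(2\psi(x)\phi_{x,y}+\psi_{x,y}\phi_{x,y}\big)dm_t.$$
By Lemma 7.1 this tends to $-\int|u|^2\operatorname{div}(\psi\operatorname{grad}\phi)$. The fields $\psi\operatorname{grad}\phi$ span all smooth compactly supported vector fields, so $d|u|^2=2\operatorname{Re}\langle Du,u\rangle$. Polarization gives item 2. ∎

### 3.3 Orthogonal Generators

For compact $K\subset M$, let $\mathcal F_K=\{u\in\mathcal F:u=0\text{ a.e. off }K\}$. Let $q_K$ be the restriction of $q$ to this closed subspace. Truncation, Lemma 3.2 and Remark 2.3 show that $\mathcal F_K\cap L^\infty$ is dense in $\mathcal F_K$.

The next lemma uses the complex scalars, through the fact that a point of $\mathbb C$ has zero capacity. The averaging over $z$ in its proof is the device of Hardt and Lin [8].

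**Lemma 3.5.** *Let $X\subset\mathcal F_b$ be an $\mathcal A$-submodule which is complete for $\|\cdot\|_q+\|\cdot\|_\infty$. For $s\in X$, define the subspace*
$$X^s=\{v\in X:\ \text{for some }c>0,\ |s|\ge c\text{ a.e. on }\{v\ne0\}\}.$$
*Then there is $s\in X$ such that $X^s$ is $\|\cdot\|_q$-dense in $X$.*

**Proof.** For $u\in X$ and $\epsilon>0$, let $O_{u,\epsilon}$ be the set of $s\in X$ such that $X^s$ contains some $v$ with $\|u-v\|_q<\epsilon$. This set is open in $X$. Since $X$ is separable for $\|\cdot\|_q$, Baire's theorem reduces the lemma to showing that each $O_{u,\epsilon}$ is dense. For this it suffices to prove the following: given $s,u\in X$, for a.e. $z\in\mathbb C$ the section $u$ lies in the $\|\cdot\|_q$-closure of $X^{s-zu}$.

Let $u_\eta=(1-\eta/|u|)_+u\in X$. Then $u_\eta\to u$ in $L^2$ as $\eta\downarrow0$, and $q(u_\eta)\le2q(u)$. By Remark 2.3 it is enough to show, for fixed $\eta>0$, that $u_\eta$ lies in that closure for a.e. $z$. Put
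$$h=\langle s,u\rangle/\max(|u|,\eta)^2\in\mathcal A.$$
On $\{u_\eta\ne0\}$ we have $\langle s-zu,u\rangle=(h-z)|u|^2$, and hence $|s-zu|\ge\eta|h-z|$.

Choose smooth $\beta_k:\mathbb C\to[0,1]$ which vanish near $0$, equal $1$ outside the disc of radius $1/k$, and satisfy $\int_{\mathbb C}|d\beta_k|^2\to0$. Then $\beta_k(h-z)u_\eta\in X^{s-zu}$. By Fubini's theorem,
$$\int_{\mathbb C}\|d[\beta_k(h-z)]\|^2\,dz\le\|dh\|^2\int_{\mathbb C}|d\beta_k|^2\longrightarrow0.$$
By Fatou's lemma and Lemma 3.2, for a.e. $z$ a subsequence of $\beta_k(h-z)u_\eta$ has bounded energy. For all but countably many $z$ the set $\{h=z\}$ is null, and then $\beta_k(h-z)u_\eta\to u_\eta$ in $L^2$. Remark 2.3 completes the proof. ∎

**Proposition 3.6.** *Let $K$ be compact and let $\Omega\supset K$ be open. There are pointwise orthogonal sections $s_1,\dots,s_n\in\mathcal F_K\cap L^\infty$ such that the sections*
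$$G\phi:=\sum_a\phi_as_a,\qquad\phi\in C_c^\infty(\Omega,\mathbb C^n),$$
*are dense in $\mathcal F_K$. Moreover, $\Gamma:=(Ds_1,\dots,Ds_n)$ vanishes off $K$, and there is a finite nonnegative matrix valued measure $\mu$ on $K$ such that*
$$q(G\phi)=\int|G\,d\phi+\Gamma\phi|^2+\int\langle d\mu\,\phi,\phi\rangle,\qquad d(G^*G)=G^*\Gamma+\Gamma^*G.\tag{3.3}$$

**Proof.** Start from $X_0=\mathcal F_K\cap L^\infty$. Given $X_{a-1}$, choose $s_a\in X_{a-1}$ by Lemma 3.5 and put
$$X_a=\{u\in X_{a-1}:\langle u,s_a\rangle=0\text{ a.e.}\}.$$
This is again a complete $\mathcal A$-module.

Suppose $v\in X_{a-1}$ and $|s_a|\ge c$ on $\{v\ne0\}$. Then $f=\langle v,s_a\rangle/\max(|s_a|,c)^2$ belongs to $\mathcal A$, and $v-fs_a\in X_a$. So $\mathcal As_a+X_a$ is dense in $X_{a-1}$. The density in Lemma 3.5 also shows that every element of $X_{a-1}$ vanishes a.e. on $\{s_a=0\}$. If $u\in X_n$, it follows that $u,s_1,\dots,s_n$ are nonzero and orthogonal a.e. on $\{u\ne0\}$. Since $E$ has rank $n$, we get $X_n=0$.

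Hence $\sum_a\mathcal As_a$ is dense in $\mathcal F_K$. To pass to smooth coefficients, cut them off inside $\Omega$, mollify, and apply Lemma 3.2 and Remark 2.3.

If $f\in C_c^\infty(M\setminus K)$, then $0=D(fs_a)=f\,Ds_a$. So $\Gamma$ vanishes off $K$. Next let $\xi\in\mathbb C^n$, $s=G\xi$, $0\le f\in C_c^\infty(M)$ and $\epsilon>0$. Choose a real $h\in C_c^\infty(M)$ with $h^2=f+\epsilon$ on $K$. Then
$$\kappa(fs,s)+\epsilon\,\kappa(s,s)=\kappa(hs,hs)\ge0.$$
Thus $f\mapsto\kappa(fs,s)$ is a positive measure carried by $K$. Polarization in $\xi$ defines $\mu$, and (3.3) follows from Proposition 3.4. ∎

## 4 Approximation by Smooth Connections

### 4.1 Results Used in the Proof of Theorem 2.6

**Lemma 4.1.** *Every $q_{\nabla,V}$ belongs to $\mathcal C$.*

**Proof.** Let $B$ be a smooth Hermitian endomorphism with compact support in a chart, and let $f$ be one of the coordinates. As $d\ge2$, the chart carries a smooth real unit one-form $\alpha$ orthogonal to $df$. Put
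$$A_k=i\sqrt2\cos(kf)\,\alpha\otimes B.$$
We claim that $q_{\nabla+A_k,V}\to q_{\nabla,V+B^2}$.

The $A_k$ are uniformly bounded, so all these forms have the same domain and uniformly equivalent norms. Let $u_k\rightharpoonup u$ be bounded in that domain. Then $u_k\to u$ in $L^2_{\rm loc}$, and the Riemann–Lebesgue lemma gives $\|A_ku_k\|^2\to\|Bu\|^2$. For $w\in C_c^\infty(E)$, orthogonality of $\alpha$ and $df$ gives
$$(\nabla u_k,A_kw)=\big(u_k,\ i\sqrt2\cos(kf)\,\nabla^*(\alpha\otimes Bw)\big)\longrightarrow0.$$
Approximating $u$ by $w$ in $L^2$ yields $(\nabla u_k,A_ku_k)\to0$. Therefore
$$q_{\nabla+A_k,V}(u_k)-q_{\nabla,V+B^2}(u_k)\to0,$$
which implies both conditions of Theorem 2.2.

By induction, $q_{\nabla,V}\in\mathcal C$ for every $\nabla$ whenever $V$ is a finite sum of such squares $B^2$. For general $V$, take a smooth partition of unity $\sum\chi_i^2=1$ with compact supports in charts. Then $V_m=\sum_{i\le m}\chi_i^2(V+1/m)$ is such a sum. Since $V_m\to V$ boundedly and pointwise, the resolvents converge strongly. ∎

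**Lemma 4.2.** *If $\tilde q\in\mathcal C$ and $W$ is a measurable unitary section of $\operatorname{End}(E)$, then $\tilde q\circ W\in\mathcal C$.*

**Proof.** The resolvent of $\tilde q\circ W$ is $W^*\tilde RW$. For smooth $W$ the lemma follows from $q_\nabla\circ W=q_{W^{-1}\nabla W}$. In general, write $W=e^{iS}$ with $S$ bounded, measurable and Hermitian, and choose smooth Hermitian $S_k\to S$ a.e. Then $e^{\pm iS_k}\to e^{\pm iS}$ strongly, so the resolvents converge strongly. ∎

### 4.2 Averaging the Generators

Let $Z$ be the $(d-2)$-skeleton of a smooth triangulation of $M$. The open set $M\setminus Z$ is homotopy equivalent to a graph, so $E$ has a smooth unitary trivialization over it. We fix one.

**Proposition 4.3.** *If $K\subset M\setminus Z$ is compact, then $q_K\in\mathcal C$.*

**Proof.** Choose an open set $\Omega$ with $K\subset\Omega\Subset M\setminus Z$. Choose a smooth unitary connection $\nabla^0$ on $E$ which equals $d$ on $\Omega$. Let $G,\Gamma,\mu$ be as in Proposition 3.6, and put $\sigma_0=\operatorname{diag}(|s_1|,\dots,|s_n|)$. Completing the nonzero vectors $\operatorname{sgn}s_a$ measurably to an orthonormal basis gives a unitary section $W$, equal to $I$ off $K$, with $G=W\sigma_0$.

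We will construct smooth pairs $(\nabla^\epsilon,V^\epsilon)$ with $q_{\nabla^\epsilon,V^\epsilon}\to q_K\circ W$. By Lemmas 4.1 and 4.2, this proves the proposition.

**Step 1: The averaged form.** Let $Y_1,\dots,Y_N$ be vector fields with compact support in $\Omega$ which span $TM$ along $K$. For $y\in\mathbb R^N$, let
$$\tau_y=e^{y_1Y_1}\circ\dots\circ e^{y_NY_N}.$$
Write $\mathbb E$ for integration in $y$ against a smooth probability density supported in $\{|y|<\epsilon\}$. Set
$$G_y=G\circ\tau_y,\qquad\Gamma_y=\tau_y^*\Gamma,\qquad\mu_y=(\tau_y^{-1})_*\mu.$$
For $\phi\in C_c^\infty(E)$, viewed on $\Omega$ as a $\mathbb C^n$ valued function, define
$$Q_y(\phi)=\int|G_y\,d\phi+\Gamma_y\phi|^2+\int\langle d\mu_y\,\phi,\phi\rangle,\qquad w_y=G\,(\phi\circ\tau_y^{-1})\in\mathcal F_K.$$
Note that $G_y\,d\phi+\Gamma_y\phi=\tau_y^*Dw_y$, and that $\tau_y$ is within $C\epsilon$ of the identity in $C^1$. So (3.3) gives
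$$e^{-C\epsilon}q(w_y)\le Q_y(\phi)\le e^{C\epsilon}q(w_y).\tag{4.1}$$

Now let
$$Q^\epsilon(\phi)=\mathbb E\,Q_y(\phi)+\epsilon^2\|\nabla^0\phi\|^2+\epsilon\|\phi\|^2.\tag{4.2}$$
Expanding the square,
$$Q^\epsilon(\phi)=\int\Big(\langle\rho\nabla^0\phi,\nabla^0\phi\rangle+2\operatorname{Re}\langle J\phi,\nabla^0\phi\rangle+\langle L\phi,\phi\rangle\Big),\tag{4.3}$$
where $\rho=\mathbb E[G_y^*G_y]+\epsilon^2I$, $J=\mathbb E[G_y^*\Gamma_y]$, and $L$ collects the terms of order zero.

For small $\epsilon$ these coefficients are smooth. Indeed, in local coordinates each averaged coefficient is a finite sum of densities of measures $\mathbb E[(\tau_y^{-1})_*(c(y,\cdot)\nu)]$, with $c$ smooth and $\nu$ a finite complex measure on $K$. The map $(y,z)\mapsto(\tau_y^{-1}z,z)$ is a submersion near $\{0\}\times K$. Each such density therefore has the form $\int k(x,z)\,\nu(dz)$ with $k$ smooth.

**Step 2: The averaged form comes from a connection.** Pull-back commutes with $d$, so (3.3) implies $J+J^*=d\rho$. Let $\sigma=\sigma_\epsilon=\rho^{1/2}$, which is smooth and invertible. It is diagonal on $\Omega$ and equals $\epsilon I$ off a compact subset of $\Omega$. Define
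$$A=\sigma^{-1}(J-\sigma\,d\sigma)\sigma^{-1},\qquad V^\epsilon=\sigma^{-1}\Big(L-\sum_iJ_i^*\rho^{-1}J_i\Big)\sigma^{-1},$$
where $J_i$ are the components of $J$ in an orthonormal coframe. Then
$$A+A^*=\sigma^{-1}(d\rho-\sigma\,d\sigma-d\sigma\,\sigma)\sigma^{-1}=0,$$
so $\nabla^\epsilon=\nabla^0+A$ is a smooth unitary connection on $E$.

By (4.2), the integrand of (4.3) is nonnegative when $\nabla^0\phi$ and $\phi$ are treated as independent variables. Hence $V^\epsilon\ge0$. Also $V^\epsilon=\epsilon^{-1}I$ off a compact set, so $V^\epsilon$ is bounded. Completing the square in (4.3) gives
$$Q^\epsilon(\phi)=q^\epsilon(\sigma_\epsilon\phi),\qquad q^\epsilon:=q_{\nabla^\epsilon,V^\epsilon}.$$

**Step 3: The upper bound.** Fix $\phi\in C_c^\infty(\Omega,\mathbb C^n)$. As $y\to0$ we have $|s_a|\circ\tau_y\to|s_a|$ in $L^2$, so $\sigma_\epsilon\phi\to\sigma_0\phi$ in $L^2$. Also $\phi\circ\tau_y^{-1}\to\phi$ in $C^1$, so $q(w_y)\to q(G\phi)$ by Lemma 3.2. From (4.1) and (4.2),
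$$q^\epsilon(\sigma_\epsilon\phi)\longrightarrow q(G\phi)=q_K(W\sigma_0\phi).$$
By Proposition 3.6, the sections $\sigma_0\phi$ are dense in the domain of $q_K\circ W$. This proves item 2 of Theorem 2.2.

**Step 4: The lower bound.** Suppose that $v_\epsilon\rightharpoonup v$ along a sequence $\epsilon\to0$, with $q^\epsilon(v_\epsilon)$ bounded. Since $C_c^\infty(E)$ is a core, we may assume $v_\epsilon=\sigma_\epsilon\phi$ with $\phi=\phi_\epsilon\in C_c^\infty(E)$. Form $w_y$ from this $\phi$, and put $\bar w_\epsilon=\mathbb E\,w_y\in\mathcal F_K$. Jensen's inequality, (4.1), (4.2) and a change of variables give
$$q(\bar w_\epsilon)\le\mathbb E\,q(w_y)\le e^{C\epsilon}q^\epsilon(v_\epsilon),\qquad\mathbb E\|w_y\|^2\le e^{C\epsilon}\|v_\epsilon\|^2,\qquad\epsilon^2\|\phi\|^2\le C\epsilon.\tag{4.4}$$
As $q_K$ is weakly lower semicontinuous, it remains to show that $W^*\bar w_\epsilon-v_\epsilon\rightharpoonup0$.

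Off $\Omega$ this difference is $-\epsilon\phi$, which tends to zero by (4.4). On $\Omega$, fix a component $a$ and write
$$r=|s_a|,\qquad r_y=r\circ\tau_y,\qquad S=\{r>0\},\qquad\theta_\epsilon=\frac{\mathbb E\,r_y}{(\mathbb E\,r_y^2+\epsilon^2)^{1/2}}\in[0,1].$$
Let $\zeta\in C_c^\infty(\Omega)$. Since $(W^*w_y)_a=r\cdot(\phi_a\circ\tau_y^{-1})$, a change of variables gives
$$\int\zeta\,(W^*\bar w_\epsilon)_a=\mathbb E\int\zeta\,r_y\phi_a+O(\epsilon)=\int\zeta\,\theta_\epsilon\,(v_\epsilon)_a+O(\epsilon).$$
So we must show that $\int\zeta(1-\theta_\epsilon)(v_\epsilon)_a\to0$.

On $S$ we have $\theta_\epsilon\to1$ in measure. The integral over $S$ therefore tends to zero by the Cauchy–Schwarz inequality. On the complement of $S$, orthogonality of the generators gives
$$\int_{\Omega\setminus S}|(v_\epsilon)_a|^2\le\epsilon^2\|\phi\|^2+\mathbb E\int_{\Omega\setminus S}r_y^2|\phi_a|^2\le C\epsilon+C\,\mathbb E\int_{S\setminus\tau_y(S)}|w_y|^2.$$
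By Lemma 3.2 and the Sobolev inequality, $\|w_y\|_{L^p}\le C\|w_y\|_q$ for some $p>2$. Hence, by (4.4), the last expectation is at most
$$C\sup_{|y|<\epsilon}\operatorname{vol}\big(S\setminus\tau_y(S)\big)^{1-2/p}.$$
This tends to zero because $1_S\circ\tau_y^{-1}\to1_S$ in $L^1$. Item 1 of Theorem 2.2 follows. ∎

### 4.3 Proof of Theorem 2.6

Each $q_\nabla$ is diamagnetic, and the inequality in Definition 2.4 passes to strong limits. So every form in $\mathcal C$ is diamagnetic.

Conversely, let $q$ be diamagnetic. Let $K_j$ be an exhaustion of $M\setminus Z$ by compact sets, each contained in the interior of the next. The set $Z$ is a locally finite union of smooth simplices of codimension at least two. It therefore has zero capacity, and $C_c^\infty(M\setminus Z)$ is dense in $H_0^1$.

Given $u\in\mathcal F$, choose $f_k\in C_c^\infty(M\setminus Z)$ with $f_k\to|u|$ in $H_0^1$. The sections $\min(|f_k|,|u|)\operatorname{sgn}u$ converge to $u$ in $L^2$, and they have bounded energy by Lemma 3.2. By Remark 2.3, $\bigcup_j\mathcal F_{K_j}$ is dense in $\mathcal F$. Since also $q_{K_j}\ge q$, Theorem 2.2 gives $q_{K_j}\to q$. Proposition 4.3 now shows that $q\in\mathcal C$. ∎

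## 5 Eigenvalue Inequalities

For a form $q$ and a bounded function $V\ge0$, let $\lambda_k(q-V)$ be the $k$-th min–max value of $q(u)-(Vu,u)$ on $\mathcal F$. We set it equal to $+\infty$ if $\dim\mathcal F<k$. For $\gamma\ge0$ put
$$S_\gamma(q,V)=\sum_{k:\ \lambda_k(q-V)<0}|\lambda_k(q-V)|^\gamma.$$

**Corollary 5.1.** *Every diamagnetic form satisfies $S_\gamma(q,V)\le\sup_\nabla S_\gamma(q_\nabla,V)$.*

**Proof.** Choose $q_j=q_{\nabla^j}\to q$, with resolvents $R_j$. For $f\in L^2(E)$ we have $R_jf\to Rf$ and
$$\|R_jf\|_{q_j}^2=(R_jf,f)\to(Rf,f)=\|Rf\|_q^2.$$
Both limits are uniform on bounded subsets of a finite dimensional space. The range of $R$ is dense in $\mathcal F$, so $\limsup_j\lambda_k(q_j-V)\le\lambda_k(q-V)$ for each $k$. Now apply Fatou's lemma to the sum over $k$. ∎

**Corollary 5.2.** *Let $q$ be a diamagnetic form on $L^2(\mathbb R^d)$ with $d\ge2$. If $\gamma\ge3/2$ and $0\le V\in L^\infty\cap L^{\gamma+d/2}$, then*
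$$S_\gamma(q,V)\le\frac{\Gamma(\gamma+1)}{(4\pi)^{d/2}\,\Gamma(\gamma+1+d/2)}\int V^{\gamma+d/2}.$$

**Proof.** Laptev and Weidl [12] proved this inequality for every magnetic form $\int|du+iAu|^2$ with real $A\in L^2_{\rm loc}$. Apply Corollary 5.1. ∎

By Weyl's law for $q=\mathcal E$, the constant cannot be lowered.

## 6 Smaller Structure Groups

**Example 6.1 (Real bundles).** Let $M$ be closed and $E=M\times\mathbb R^3$. The form $q(u)=\int(|du|^2+u_3^2)$ is diamagnetic, but it is not a limit of forms of orthogonal connections.

Indeed, suppose $q_{\nabla^j}\to q$. Then there are $u_j\to e_1$ and $v_j\to e_2$ with energies tending to zero. After truncation, $|u_j|,|v_j|\le1$. The cross product is parallel, so $u_j\times v_j\to e_3$ with energy tending to zero. This contradicts $q(e_3)>0$.

A connection on a principal bundle acts in all representations at once. For $U(1)$, Theorem 2.6 describes the limits in each nontrivial character separately. The next theorem shows that these limits constrain one another.

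**Theorem 6.2.** *Let $M$ be a closed surface and let $m,N$ be positive integers. Let $A_j$ be smooth real one-forms, and put $\nabla_j^k=d+ikA_j$. Suppose that for $k\in\{1,m,N\}$ there are constants $\psi(k)\in[0,\infty)$ with*
$$q_{\nabla_j^k}\longrightarrow\mathcal E+\psi(k)\|\cdot\|^2.$$
*If $\psi(N)=0$, then $\psi(m)\le\psi(1)$.*

**Proof.** **Step 1: Localization.** Let $O\subset M$ be open, and suppose that $v_j\in H^1(O)$ converge in $L^2(O)$ to a constant $c$. For $\zeta\in C_c^\infty(O,[0,1])$,
$$q_{\nabla_j^k}(\zeta v_j)=\int\zeta^2|\nabla_j^kv_j|^2+\int|v_j|^2\big(|d\zeta|^2-\tfrac12\Delta(\zeta^2)\big).$$
The last integral tends to $|c|^2\mathcal E(\zeta)$. Applying Theorem 2.2 and letting $\zeta\uparrow1_O$ gives
$$\liminf_j\int_O|\nabla_j^kv_j|^2\ge\psi(k)\,|c|^2\operatorname{vol}(O).\tag{6.1}$$

By Theorem 2.2, truncation and smoothing, there are smooth functions $u_j,w_j\to1$ in $L^2$ with $|u_j|,|w_j|\le1$ and
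$$\limsup_j\|\nabla_j^1u_j\|^2\le\psi(1)\operatorname{vol}(M),\qquad\|\nabla_j^Nw_j\|\to0.$$
Let $B$ be a smooth open disc. Applying (6.1) to $u_j$ on $M\setminus\bar B$ shows that
$$\limsup_j\int_B|\nabla_j^1u_j|^2\le\psi(1)\operatorname{vol}(B).\tag{6.2}$$

**Step 2: Taking an $N$-th root.** Fix $\eta\in(0,1)$ and put $a=\eta^N/4$. The function $g_j=u_j^N\bar w_j$ tends to $1$ in $L^2$, and
$$|dg_j|\le N|\nabla_j^1u_j|+|\nabla_j^Nw_j|.$$
By (6.2), we may choose $B$ so small that $\int_B|\det dg_j|<\pi a^2$ for large $j$.

We claim that $g_j$ has a continuous logarithm on $O_j=\{x\in B:|g_j|>a\}$. If not, $g_j$ has nonzero winding number along some simple closed polygon in $O_j$. This polygon bounds a disc in $B$, and the image of that disc covers $\{|z|<a\}$. This contradicts the bound on $\int_B|\det dg_j|$.

We may therefore write $\operatorname{sgn}g_j=e^{iN\theta_j}$ on $O_j$ with $\theta_j$ smooth. The unimodular function $z_j=e^{-i\theta_j}\operatorname{sgn}u_j$ satisfies $z_j^N=\operatorname{sgn}w_j$. Hence
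$$|\nabla_j^mz_j^m|=\frac mN|\nabla_j^N\operatorname{sgn}w_j|\le\frac mN\,\frac{|\nabla_j^Nw_j|}{|w_j|}.\tag{6.3}$$

**Step 3: A test function of charge $m$.** Let $f_j=(|u_j|-\eta)_+(2|w_j|-1)_+$. Its support in $B$ is contained in $O_j$, so $v_j=f_jz_j^m$ extends by zero to $B$. By (6.3),
$$|\nabla_j^mv_j|\le|\nabla_j^1u_j|+C|\nabla_j^Nw_j|.\tag{6.4}$$

The functions $h_j=f_je^{-im\theta_j}$ are bounded in $H^1(B)$, because $|d\theta_j|\le|dg_j|/(Na)$. Along a subsequence they converge in $L^2(B)$ to some $h\in H^1(B)$ with $h^N=(1-\eta)^N$. Since $h$ takes finitely many values, it is a constant of modulus $1-\eta$. Thus $v_j=h_j(\operatorname{sgn}u_j)^m\to h$ in $L^2(B)$.

Combining (6.1), (6.2) and (6.4) gives $(1-\eta)^2\psi(m)\le\psi(1)$. Let $\eta\downarrow0$. ∎

**Corollary 6.3.** *Let $M$ be a closed surface and let $X_t$ be the diffusion generated by $\Delta$. Let $\Theta_t$ be an independent process on $U(1)$ which, at rate one, is multiplied by $i$ or $-i$ with equal probability. Then $(X_t,\Theta_t)$ is a reversible $U(1)$-invariant Markov process covering $X_t$. Its semigroup on $L^2(M\times U(1))$ is not a strong limit of semigroups of horizontal lifts of $X_t$ for smooth connections.*

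**Proof.** The first assertion is clear. On the $k$-th Fourier mode in the fiber, the horizontal lift for a connection form $A$ has form $q_{d+ikA}$. On the same mode, $(X_t,\Theta_t)$ has form $\mathcal E+\psi(k)\|\cdot\|^2$ with $\psi(k)=1-\cos(k\pi/2)$. Here $\psi(4)=0$, while $\psi(2)=2>1=\psi(1)$. Theorem 6.2 excludes convergence. ∎

## 7 Appendix

### 7.1 Moments of the Heat Kernel

**Lemma 7.1.** *For $\phi,\psi\in C_c^\infty(M)$, the following limits hold boundedly and pointwise in $x$ as $t\downarrow0$:*
$$\frac1t\int p_t(x,y)\,\phi_{x,y}\,dy\to\Delta\phi(x),\qquad\frac1{2t}\int p_t(x,y)\,\phi_{x,y}\overline{\psi_{x,y}}\,dy\to\langle d\phi,d\psi\rangle(x),$$
$$\frac1t\int p_t(x,y)\,|\phi_{x,y}|^4\,dy\to0.$$

**Proof.** The first expression equals $t^{-1}\int_0^tP_s\Delta\phi\,ds+k_t\phi$, and the time average tends boundedly to $\Delta\phi$. Choose $\chi\in C_c^\infty(M,[0,1])$ equal to one near $\operatorname{supp}\phi$. On $\operatorname{supp}\phi$ we have $0\le k_t\le t^{-1}(\chi-P_t\chi)$, and the right side tends boundedly to $-\Delta\chi=0$. This proves the first limit.

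For the other two, expand the integrand as a linear combination of increments of monomials in $\phi,\bar\phi,\bar\psi$. The coefficients are bounded and depend only on $x$, so the first limit applies to each term. We obtain the Laplacians at $y=x$ of $\frac12\phi_{x,y}\overline{\psi_{x,y}}$ and of $|\phi_{x,y}|^4$. These are $\langle d\phi,d\psi\rangle(x)$ and $0$. ∎
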